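\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\defn}[1]{\textsf{#1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\XX}{\mathbb X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\lp}[1]{{}^{\perp}#1}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Thi}{Thick}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\LL}{LL}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
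\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Elliptic Artin groups and thick subcategories]{Elliptic Artin groups, thick subcategories and the $K(\pi,1)$ property: the tubular case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{elliptic Artin groups, Garside groups, Hurwitz action, thick subcategories, weighted projective lines}

\begin{document}

\begin{abstract}
For a weighted projective line $\XX$ of tubular type, the thick subcategories of $\coh(\XX)$ generated by exceptional sequences are known to form an interval in the hyperbolic cover of an elliptic Weyl group. We lift this description, together with Hurwitz transitivity, to the elliptic Artin group. More strongly, we show that the nerve of the interval is homotopy equivalent to the regular orbit space, and that it is aspherical. This proves the $K(\pi,1)$ property in the types $D_4^{(1,1)}$, $E_6^{(1,1)}$, $E_7^{(1,1)}$, $E_8^{(1,1)}$, and for the discriminants of the simple elliptic hypersurface singularities.
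\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Call a thick subcategory \defn{exceptional} if it is generated by an exceptional sequence. The exceptional subcategories of a hereditary module category correspond to non-crossing partitions \cite{IT09,IS10,HK16}. Baumeister, Wegener and Yahiatene \cite{BWY18} found the analogue for a weighted projective line $\XX$ of tubular type. There the reflection group is an elliptic Weyl group of type $D_4^{(1,1)}$, $E_6^{(1,1)}$, $E_7^{(1,1)}$ or $E_8^{(1,1)}$. Their theorem describes the poset $\cE$ of exceptional subcategories of $\coh(\XX)$ through those reduced reflection factorizations of a Coxeter transformation which generate the group. In type $D_4^{(1,1)}$ one must also select one of two Hurwitz orbits.

Baumeister and Wegener \cite{BW24}, building on \cite{BWY21}, removed both restrictions by passing to Saito's \defn{hyperbolic cover} $W$ of the elliptic Weyl group. For a Coxeter transformation $c\in W$, the set $\Red_T(c)$ of all reduced reflection factorizations is one Hurwitz orbit, and $\cE$ is isomorphic to the interval $[\id,c]$. Curves over more general fields are treated in \cite{BBNS25}.

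These are results about the reflection group $W$. This group is a quotient of the \defn{elliptic Artin group} $\Art(W)=\pi_1(Y)$, where $Y$ is the regular orbit space of Looijenga and van der Lek \cite{Loo80,Lek83} (see Section~\ref{sub:orbit}). The $K(\pi,1)$ problem for $Y$ is one of the motivations named in \cite{BW24}. We solve it by showing that the labelled poset $\cE\cong[\id,c]$ carries the entire homotopy type of $Y$. Let $K$ be the \defn{interval complex}, whose simplices are the length-additive factorizations of the elements of $[\id,c]$. Throughout, $\XX$ is tubular and defined over an algebraically closed field of characteristic zero.

\begin{theorem}\label{thm:main}
The regular orbit space $Y$ is homotopy equivalent to the interval complex $K$, and both are aspherical.
\end{theorem}

On fundamental groups, our arguments lift the theorems of \cite{BWY18,BW24} from $W$ to $\Art(W)$. We write $R_FE$ for the right mutation of an exceptional pair $(E,F)$.

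\begin{theorem}\label{thm:lift}
The reflections $s_{[E]}$ of the exceptional sheaves $E$ have lifts $g_E\in\Art(W)$, and $c$ has a lift $\delta$, with the following properties.
\begin{itemize}
\item[(a)] The $g_E$ generate $\Art(W)$, with defining relations $g_Eg_F=g_Fg_{R_FE}$ for the exceptional pairs $(E,F)$.
\item[(b)] We have $\delta=g_{E_1}\cdots g_{E_k}$ if and only if $(E_1,\dots,E_k)$ is a complete exceptional sequence. These factorizations form one Hurwitz orbit, which projects bijectively onto $\Red_T(c)$.
\item[(c)] The map $\Thi(E_1,\dots,E_k)\mapsto g_{E_1}\cdots g_{E_k}$ is an isomorphism from $\cE$ onto the poset of left divisors of $\delta$ in the monoid generated by the $g_E$.
\end{itemize}
\end{theorem}

Asphericity of $K$ would follow from Garside theory if $\cE$ were a lattice. It is not, but the missing meets and joins exist as non-exceptional thick subcategories.

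\begin{theorem}\label{thm:garside}
The poset $\cE$ is not a lattice. It is contained in a lattice $\cL$ of thick subcategories of $\coh(\XX)$ which is the lattice of simple elements of a Garside group (with infinitely many atoms), and $\Art(W)$ embeds in this group.
\end{theorem}

\begin{corollary}\label{cor:geom}
\begin{itemize}
\item[(a)] The four tubular elliptic Artin groups are torsion-free.
\item[(b)] Let $C$ be a complex elliptic curve and $Q$ the root lattice of type $D_4$, $E_6$, $E_7$ or $E_8$. The complement in $Q\otimes_\ZZ C$ of the kernels of the roots is aspherical.
\item[(c)] The local complement of the discriminant in the base of the semi-universal deformation of a simple elliptic singularity $\widetilde E_6$, $\widetilde E_7$ or $\widetilde E_8$ is aspherical.
\end{itemize}
\end{corollary}

For $\XX$ of domestic type the reflection group is an affine Coxeter group, and the corresponding results are due to McCammond--Sulway \cite{MS17} and Paolini--Salvetti \cite{PS21}. The proof of the $K(\pi,1)$ conjecture announced in \cite{Ope26} concerns Coxeter systems, whereas our $W$ is not a Coxeter group \cite{BW24}. A paper of Baumeister, McCammond and Neaime on a dual presentation in type $D_4^{(1,1)}$ is listed in \cite{BWY18} as in preparation. We have not seen it, and it may overlap with that case of Theorem~\ref{thm:lift}(a). Our methods do not reach the wild type.

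Section~\ref{sec:prelim} fixes notation and states the results of \cite{BWY18,BW24} on which we build. In Section~\ref{sec:lattice} we construct $\cL$ and show that $K$ is aspherical. The construction is a categorical form of the completion in \cite{MS17}, carried out at every slope, and the descent from $\cL$ to $\cE$ follows \cite[Section~6]{PS21}. For the relevant thick subcategories see also \cite{Che23,Ela24}, and for categorifications in types $B$ and affine $A$ see \cite{Che26}.

In Section~\ref{sec:LL} we study a Lyashko--Looijenga map, following the strategy of Bessis \cite{Bes15} for finite complex reflection groups. For the three singularities, the covering property of this map is due to Jaworski \cite{Jaw86}. Its extension to the cusps and the description of its fibres by distinguished bases are due to Hertling and Roucairol \cite{HR18}. We derive the versions we need from theta functions, which also covers $D_4^{(1,1)}$. The main theorems are proved in Section~\ref{sec:proofs}.

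\section{Elliptic Weyl groups and interval complexes}\label{sec:prelim}

This section introduces the two spaces that are to be compared.

\subsection{The hyperbolic cover}
The weight sequence $(p_1,\dots,p_r)$ of $\XX$ is $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Consider the affine Dynkin diagram which is a star with centre $t$ and arms of $p_1-1,\dots,p_r-1$ vertices. Let $\alpha_0,\dots,\alpha_n$ be its simple roots, $V_0$ their real span, $Q_0$ the root lattice, $\Phi_0$ the set of real roots and $W_0$ the Weyl group. Put $N=n+2$.

Let $b=\sum m_i\alpha_i$ be the null root and $m=m_t=\operatorname{lcm}(p_1,\dots,p_r)$. Along an arm of weight $p$ the coefficients $m_i$ are $m/p,2m/p,\dots,(p-1)m/p$, starting at the outer end. Hence
\begin{equation}\label{eq:marks}
m_i<m\quad\text{for } i\ne t,\qquad 2\textstyle\sum_i m_i=Nm .
\end{equation}
Let $V_{\rm arm}$ and $W_{\rm arm}$ be the span and the Weyl group of the $\alpha_i$ with $i\neq t$.

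Put $V=V_0\oplus\RR a$, with $a$ in the radical. The elliptic root system is $\Phi=\Phi_0+\ZZ a$. Adjoin a vector $\Lambda$ with $(\Lambda\mid\alpha_i)=\delta_{it}$ and $(\Lambda\mid a)=(\Lambda\mid\Lambda)=0$. The hyperbolic cover $W$ is generated by the set $T$ of reflections $s_\alpha$, $\alpha\in\Phi$, of $V\oplus\RR\Lambda$. We fix
\[
c=c_0\,s_{\alpha_t}s_{\alpha_t+a},\qquad c_0=\prod_{i\ne t}s_{\alpha_i}.
\]
As usual, $\ell_T$ is the reflection length, and $v\le w$ means $\ell_T(v)+\ell_T(v^{-1}w)=\ell_T(w)$.

\subsection{The regular orbit space}\label{sub:orbit}
The form is non-degenerate on $\mathfrak h=(V_0\oplus\RR\Lambda)\otimes\CC$. Put $\tau(x)=(b\mid x)$ and
\[
\Omega=\{x\in\mathfrak h\mid \tau(x)\in\HH\},
\]
where $\HH$ is the upper half-plane. We regard $x$ as a linear form on $V\oplus\RR\Lambda$ with value $1$ on $a$. Then $W$ acts on $\Omega$ by $s_{\alpha+ka}(x)=x-((\alpha\mid x)+k)\alpha$. This identifies $W$ with $W_0\ltimes Q_0$, and the translation by $b$ is central. On $\Omega/\CC b\cong\HH\times(Q\otimes\CC)$, where $Q$ is the finite root lattice, $W$ acts through the maps
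\begin{equation}\label{eq:torus}
(\tau,v)\mapsto(\tau,wv+\nu+\tau\nu'),\qquad w\in W_{\rm fin},\ \nu,\nu'\in Q .
\end{equation}

The action on $\Omega$ is properly discontinuous \cite{Loo80}. The imaginary part of $x\in\Omega$ lies in the interior of the Tits cone. So the stabilizer of $x$ is conjugate to a point stabilizer in the affine Weyl group of a proper subdiagram. It is therefore a finite simply-laced Weyl group of rank at most $n$, generated by elements of $T$. Let $\Omega^{\rm reg}$ be the complement of the mirrors. The \defn{regular orbit space} is $Y=\Omega^{\rm reg}/W$.

The next lemma goes back to Saito \cite{Sai85}.

\begin{lemma}\label{lem:eigen}
There is $v_0\in V_{\rm arm}$ such that $\Omega^c=\Omega\cap(v_0+\CC b+\CC\Lambda)$ lies in $\Omega^{\rm reg}$ and $c$ acts on $\Omega^c$ as the translation by $b/m$. Moreover, $c^m$ is the translation by $b$, and $c$ commutes with the translation by $\Lambda$.
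\end{lemma}

\begin{proof}
We have $c(x)=c_0(x+\alpha_t)$ and $\alpha_t=b/m-\omega$, where $\omega\in V_{\rm arm}$ is the sum of the fundamental weights of $W_{\rm arm}$ at the neighbours of $t$. The element $c_0$ has order $m$, fixes $b$ and $\Lambda$, and fixes no non-zero vector of $V_{\rm arm}$. Let $v_0$ be the fixed point of $v\mapsto c_0(v-\omega)$. Only the regularity remains to be checked.

Let $x\in\Omega^c$ and $\alpha\in\Phi_0$. If $\alpha$ involves $\alpha_t$, then $(\alpha\mid x)$ is not real. Otherwise $\alpha$ belongs to an arm of type $A_{p-1}$. In standard coordinates $c_0$ acts there as a $p$-cycle, and all coordinates of $-\omega$ are congruent to $1/p$ modulo $\ZZ$. So the coordinates of $v_0$ are pairwise incongruent modulo $\ZZ$, and $(\alpha\mid x)=(\alpha\mid v_0)\notin\ZZ$.
\end{proof}

\subsection{Exceptional sequences}
Write $\cH=\coh(\XX)$ and identify $K_0(\cH)\otimes\RR$ with $V$ as in \cite{BWY18}. For a subcategory $A$, let $A^\perp$ consist of the $X$ with $\operatorname{Ext}^*(A,X)=0$, and define $\lp A$ dually. Thick subcategories of $\cH$ are identified with those of $D^b(\cH)$ \cite{Br07}. If $A$ is admissible, for instance exceptional, and $C\supseteq A$ is thick, then
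\begin{equation}\label{eq:adm}
\lp{(A^\perp)}=A=(\lp A)^\perp,\qquad C=\Thi(A,\,C\cap\lp A)=\Thi(C\cap A^\perp,\,A).
\end{equation}

\begin{theorem}[{\cite[Proposition~1.2, Theorems~1.3, 1.4]{BW24}, \cite[Section~4]{BWY18}}]\label{thm:known}
We have $\ell_T(c)=N$, and the Hurwitz action on $\Red_T(c)$ is transitive. Replacing each sheaf $E$ by $s_{[E]}$ gives a braid group equivariant bijection from the complete exceptional sequences onto $\Red_T(c)$. The map $\Thi(E_1,\dots,E_k)\mapsto s_{[E_1]}\cdots s_{[E_k]}$ is an isomorphism of posets $\cE\to[\id,c]$.
\end{theorem}

We use three consequences.
\begin{itemize}
\item[(H1)] The roots of any element of $\Red_T(c)$ form a basis of $V$, since Hurwitz moves preserve their span.
\item[(H2)] For $w\le c$, the Hurwitz action on $\Red_T(w)$ is transitive. Indeed, complete two factorizations of $w$ by the same factorization of $w^{-1}c$. They then come from complete exceptional sequences of one perpendicular category, and these are related by mutations (see \cite[proof of Lemma~4.5]{BWY18}).
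\item[(H3)] Let $A,B\in\cE$ correspond to $v,w$. Then $A\subseteq B^\perp$ if and only if $vw\le c$ and $\ell_T(vw)=\ell_T(v)+\ell_T(w)$. In this case $\Thi(A,B)$ corresponds to $vw$. This holds because exceptional sequences can be completed.
\end{itemize}

\subsection{Germs and their nerves}
By a \defn{germ} we mean a set $P$ with a partial product and a unit $1$, subject to two conditions. First, $(xy)z$ is defined if and only if $x(yz)$ is, and then they agree. Second, there is an additive function $P\to\ZZ_{\ge0}$ vanishing only at $1$.

Let $P_d$ be the set of $d$-tuples whose product is defined. These sets form a simplicial set: the outer faces omit the first or the last entry, and the inner faces multiply two neighbours. Its realization $K(P)$ has the fundamental group
\[
G(P)=\langle P\mid x\cdot y=xy\text{ whenever $xy$ is defined}\rangle .
\]
A point of $K(P)$ is a finite subset of $(0,1)$, labelled by elements of $P\setminus\{1\}$ whose product from left to right is defined. Labels multiply when points collide, and disappear at $0$ and $1$.

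The poset $\cE$ is a germ, with $AB=\Thi(A,B)$ defined when $A\subseteq B^\perp$. By (H3) the interval complex is $K=K(\cE)$.

A germ is a \defn{Garside germ} if it is cancellative and is a lattice for both left and right divisibility, with the same greatest element $\delta$. We define $\partial x$ by $x\,\partial x=\delta$.

\begin{theorem}[{\cite[Sections~3 and~7]{Bes06}; see also \cite[Chapter~VI]{DDGKM}, \cite{CMW04}}]\label{thm:germ}
Let $P$ be a Garside germ, not necessarily finite.
\begin{itemize}
\item[(a)] The submonoid of $G(P)$ generated by $P$ is a Garside monoid, and $P$ with its partial product is the set of divisors of $\delta$ in it.
\item[(b)] Each element of $G(P)$ is uniquely of the form $\delta^kx_1\cdots x_l$ with $k\in\ZZ$, $x_j\in P\setminus\{1,\delta\}$ and $\partial x_j\wedge x_{j+1}=1$.
\item[(c)] The space $K(P)$ is aspherical.
\end{itemize}
\end{theorem}

\section{A lattice of thick subcategories}\label{sec:lattice}

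The aim of this section is to embed $\cE$ in a Garside germ and to deduce that $K$ is aspherical.

\subsection{Tubes}
Every indecomposable sheaf is semistable of some slope $\mu\in\mathbb Q\cup\{\infty\}$. For each $\mu$, an autoequivalence of $D^b(\cH)$ carries the category $\cH_\mu$ of semistable sheaves of slope $\mu$ onto the category $\cH_\infty$ of torsion sheaves \cite{GL87,LM93,Mel04}. Thus $\cH_\mu$ is an orthogonal sum of tubes $\cT_{\mu,1},\dots,\cT_{\mu,r}$ of ranks $p_1,\dots,p_r$ and of tubes of rank one. Let $\cT_{\mu,0}$ be the sum of the latter.

A thick subcategory $A$ is \defn{cyclic at $\mu$} if it contains an indecomposable object of $\cH_\mu$ whose length in $\cH_\mu$ equals the rank of its tube. For $\mu=\infty$, the Euler form of such an object with a vector bundle $E$, in either order, is $\pm\rk E$. Hence
\begin{equation}\label{eq:cyclic}
A\text{ cyclic at }\mu\quad\Longrightarrow\quad A^\perp\subseteq\cH_\mu\ \text{ and }\ \lp A\subseteq\cH_\mu .
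\end{equation}
For a thick subcategory $A$ of a tube, put $\varepsilon(A)=1$ if $A$ is cyclic and $\varepsilon(A)=0$ otherwise. The following facts are known \cite{Di09}; we recall the argument.

\begin{lemma}\label{lem:tube}
Let $A,B$ be thick subcategories of a tube $\cT$ of rank $p$.
\begin{itemize}
\item[(a)] $A$ is admissible in $D^b(\cT)$. It is exceptional if and only if $\varepsilon(A)=0$.
\item[(b)] If $A\subseteq B^\perp$, then $\varepsilon(\Thi(A,B))=\varepsilon(A)+\varepsilon(B)$.
\end{itemize}
\end{lemma}

\begin{proof}
The bricks of $\cT$ are the indecomposables of length at most $p$, and those of length less than $p$ are exceptional. There are non-zero maps in both directions between any two bricks of length $p$. So if $A\neq0$ has no exceptional object, it is generated by one such brick, and it is a perpendicular category of $p-1$ simple objects.

If $A$ contains an exceptional object $E$ of length $l$, then $A=\Thi(A\cap E^\perp,E)$. The category $E^\perp\cap\cT$ is the product of a tube of rank $p-l$ and a module category of type $A_{l-1}$, and all thick subcategories of the second factor are exceptional. By induction, $A$ is generated by a semiorthogonal sequence consisting of exceptional objects and at most one brick of length $p$. Hence $A$ is admissible, and it is exceptional if it is not cyclic.

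A cyclic subcategory is not exceptional, because its Euler form is degenerate. This proves (a). Part (b) follows, since $A$ and $B$ cannot both be cyclic.
\end{proof}

\subsection{The completion}
Fix $\mu$. For $i\geq 1$ let $\cP_{\mu,i}$ be the finite lattice of thick subcategories of $\cT_{\mu,i}$. Let $\cP_{\mu,0}=\{0,\cT_{\mu,0}\}$, which we treat as the lattice of a single tube of rank one. We view $\cP_\mu=\prod_{i=0}^r\cP_{\mu,i}$ as a set of thick subcategories of $\cH_\mu$. Each $A=(A_i)\in\cP_\mu$ has a \defn{type} $(\varepsilon(A_i))_i\in\{0,1\}^{r+1}$. By Lemma~\ref{lem:tube}, the identities \eqref{eq:adm} hold in $\cP_\mu$ for perpendicular categories taken in $\cH_\mu$, and taking these replaces a type by its complement.

\begin{definition}
An element of $\cP_\mu$ is \defn{mixed} if its type is neither $\mathbf 0=(0,\dots,0)$ nor $\mathbf 1=(1,\dots,1)$. Let $\cL$ consist of $\cE$ and the mixed subcategories of all slopes, and put
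\[
\cF_\mu=\{A\in\cL\mid A\subseteq\cH_\mu\text{ or }A^\perp\subseteq\cH_\mu\}.
\]
\end{definition}

By \eqref{eq:cyclic}, both perpendicular categories of a mixed subcategory are mixed of the same slope. So $A\mapsto A^\perp$ and $A\mapsto\lp A$ are mutually inverse order reversing bijections of $\cL$. They preserve $\cF_\mu$, because $A^\perp$ is the Auslander--Reiten translate of $\lp A$.

\begin{lemma}\label{lem:lattice}
\begin{itemize}
\item[(a)] The map $A\mapsto A\cap\cH_\mu$ is an isomorphism of posets $\cF_\mu\to\cP_\mu$, compatible with perpendicular categories.
\item[(b)] The sets $\cF_\mu$ and $\cL$ are closed under finite intersections.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The set $\cF_\mu$ consists of the elements of $\cP_\mu$ of type different from $\mathbf 1$ and of the categories $\lp B$ with $B\in\cP_\mu$ of type $\mathbf 0$. The map fixes the former. It sends the latter to the categories $\lp B\cap\cH_\mu$, which are exactly the elements of type $\mathbf1$. Since $B=(\lp B\cap\cH_\mu)^\perp\cap\cH_\mu$, the map is bijective, reflects inclusions and respects perpendicular categories.

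(b) Let $A,A'\in\cF_\mu$. If one of them lies in $\cH_\mu$, then $A\cap A'$ is an element of $\cP_\mu$ of type different from $\mathbf1$. Otherwise $A=\lp B$ and $A'=\lp{B'}$ with $B,B'$ of type $\mathbf 0$. The category $\Thi(B,B')$ has no component in $\cT_{\mu,0}$, so it belongs to $\cF_\mu$. Hence so does its left perpendicular category $A\cap A'$.

Now let $A,A'\in\cL$ and $C=A\cap A'$. If $C$ is cyclic at some $\mu$, then $A,A'\in\cF_\mu$ by \eqref{eq:cyclic}, and we are done. Otherwise let $C_0$ be generated by a longest exceptional sequence in $C$. An indecomposable object of $C\cap C_0^\perp$ would generate a non-cyclic subcategory of a tube. This contains an exceptional object, which contradicts maximality. So $C=C_0\in\cE$ by \eqref{eq:adm}.
\end{proof}

Thus $\cL$ is a lattice with $A\vee B=\lp{(A^\perp\cap B^\perp)}$, and each $\cF_\mu$ is a sublattice. We put $AB=A\vee B$ whenever $A\subseteq B^\perp$. This extends the product of $\cE$.

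\begin{proposition}\label{prop:garside}
The sets $\cL$ and $\cF_\mu$ are Garside germs, in which left and right divisibility both coincide with inclusion. The homomorphism $G(\cF_\mu)\to G(\cL)$ is injective.
\end{proposition}

\begin{proof}
Each of $(AB)C$ and $A(BC)$ is defined precisely if $A\subseteq B^\perp$ and $A,B\subseteq C^\perp$, and each then equals $A\vee B\vee C$.

Give an exceptional subcategory the length $\rk K_0$, and give $A\in\cP_\mu\cong\cF_\mu$ the length
\[
\sum_{i=1}^r\big(\rk K_0(A_i)-\varepsilon(A_i)\big)+\frac{2}{r+1}\sum_{i=0}^r\varepsilon(A_i).
\]
The two definitions agree in the types $\mathbf0$ and $\mathbf1$, because $N=2+\sum(p_i-1)$. If one factor of a product is mixed of slope $\mu$, then both factors lie in $\cF_\mu$. So the length is additive by Lemma~\ref{lem:tube}. After multiplication by $r+1$ it shows that $\cL$ is a germ.

For $A\subseteq C$ in $\cL$ we claim that
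\begin{equation}\label{eq:ortho}
C=A\,(C\cap\lp A)=(C\cap A^\perp)\,A .
\end{equation}
If $A$ is exceptional, this is \eqref{eq:adm}. If $A$ is mixed of slope $\mu$, then $C\in\cF_\mu$ by \eqref{eq:cyclic}, and it is \eqref{eq:adm} in $\cP_\mu$. Hence both divisibility orders are inclusion.

Suppose that $AB=C$, and put $B'=C\cap\lp A\supseteq B$. Then $B'\cap\lp B=C\cap\lp C=0$, so \eqref{eq:ortho} gives $B'=B$. Cancellation on the other side is symmetric. Therefore $\cL$ is a Garside germ, with $\delta=\cH$ and $\partial A=\lp A$. The same holds for $\cF_\mu$. The inclusion $\cF_\mu\subseteq\cL$ respects $\delta$, $\partial$ and meets, so it takes normal forms to normal forms. Injectivity follows from Theorem~\ref{thm:germ}(b).
\end{proof}

\subsection{Asphericity of the interval complex}

\begin{lemma}\label{lem:diagonal}
The space $K(\cF_\mu\cap\cE)$ is aspherical, and its fundamental group injects into $G(\cF_\mu)$.
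\end{lemma}

\begin{proof}
We have $K(\cF_\mu)=\prod_iK(\cP_{\mu,i})$. Given a point of $K(\cP_{\mu,i})$, place at $0$ the label which completes the product of its labels to $\cT_{\mu,i}$. Extend this configuration from $[0,1)$ to $\RR$ by the rule that a label $A$ at $s$ gives the label $\partial\partial A$ at $s+1$. The product over every half-open unit interval is then $\cT_{\mu,i}$. So translation defines a continuous action of $\RR$ on $K(\cP_{\mu,i})$.

By Lemma~\ref{lem:tube}(b), exactly one label in each period is cyclic. Its position is an equivariant map $K(\cP_{\mu,i})\to\RR/\ZZ$, which is therefore a fibre bundle. The product of these maps is a bundle $K(\cF_\mu)\to(\RR/\ZZ)^{r+1}$. Its fibre over $0$ is the nerve of the elements of type $\mathbf0$, and is connected.

The elements of $\cF_\mu\cap\cE$ are those of type $\mathbf0$ or $\mathbf1$. Hence $K(\cF_\mu\cap\cE)$ is the restriction of this bundle to the diagonal circle. The torus and $K(\cF_\mu)$ are aspherical, so both claims follow from the homotopy sequences of the two bundles.
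\end{proof}

\begin{proposition}\label{prop:aspherical}
The complex $K=K(\cE)$ is aspherical, and $G(\cE)\to G(\cL)$ is injective.
\end{proposition}

\begin{proof}
A simplex of $K(\cL)$ outside $K$ has a mixed entry, say of slope $\mu$. By \eqref{eq:cyclic} all its entries lie in $\cH_\mu$, so it belongs to $K(\cF_\mu)$ for exactly one $\mu$. Hence $K(\cL)$ is the pushout of
\[
K\longleftarrow\coprod_\mu K(\cF_\mu\cap\cE)\longrightarrow\coprod_\mu K(\cF_\mu).
\]
By Proposition~\ref{prop:garside} and Lemma~\ref{lem:diagonal}, each $G(\cF_\mu\cap\cE)$ injects into $G(\cL)$, and hence into $G(\cE)$. By van Kampen's theorem, $G(\cL)$ is the fundamental group of a tree of groups with injective edge maps. So the vertex group $G(\cE)$ injects.

Lift the pushout to the universal cover of $K(\cL)$, which is contractible. The components over $K(\cF_\mu\cap\cE)$ and over $K(\cF_\mu)$ are contractible. The Mayer--Vietoris sequence shows that the components over $K$ are acyclic. They are universal covers of $K$, so they are contractible.
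\end{proof}

\section{The Lyashko--Looijenga map}\label{sec:LL}

In this section we describe the points of $Y$ by configurations in $\CC$ that are labelled by factorizations of $c$.

\subsection{The discriminant}
A holomorphic function $f$ on $\Omega$ has \defn{level} $k$ if $f(x+zb)=e^{-2\pi ikz}f(x)$ for all $z\in\CC$. Put $M=\HH\times\CC^{n+1}$. We use the following classical results.

\begin{theorem}[{\cite{Loo76,BS78}; see also \cite{Sai90} and \cite[Chapter~13]{Kac90}}]\label{thm:chevalley}
\begin{itemize}
\item[(a)] There are $W$-invariant functions $\theta_0,\dots,\theta_n$ of levels $m_0,\dots,m_n$ which freely generate the algebra of invariants of non-negative levels, both over $\mathcal O(\HH)$ and on each fibre of $\tau$. The map $\pi=(\tau,\theta_0,\dots,\theta_n)$ identifies $\Omega/W$ with $M\setminus(\HH\times\{0\})$.
\item[(b)] The action of $\mathrm{SL}_2(\ZZ)$ on $\HH$ lifts to an action on $\Omega$ which normalizes $W$ and commutes with the translations by $\CC b$.
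\end{itemize}
\end{theorem}

Let $\CC^*$ act on $M$ with weights $m_i$ on the $\theta_i$. Put $e^\lambda(x)=\exp(-2\pi i(\lambda\mid x))$. As fundamental weights of $W_0$ we take $\Lambda_i=\frac{m_i}{m}\Lambda+\omega_i$. Here $\omega_t=0$, and the other $\omega_i\in V_{\rm arm}$ are the fundamental weights of $W_{\rm arm}$. With $\rho=\sum\Lambda_i$, the Weyl--Kac denominator
\[
A_\rho=\sum_{w\in W_0}\det(w)e^{w\rho}=e^\rho\prod_{\alpha>0}(1-e^{-\alpha})^{\operatorname{mult}\alpha}
\]
vanishes exactly on the mirrors, to first order. Its square is an invariant of level $Nm$, by \eqref{eq:marks}. It is a reduced equation of a hypersurface $D\subset M$, and $Y=M\setminus D$.

Let $Z\subset M$ be the \defn{axis}, given by $\theta_i=0$ for all $i\ne t$. By Lemma~\ref{lem:eigen}, invariants of level strictly between $0$ and $m$ vanish on $\Omega^c$. So $\pi$ maps $\Omega^c$ onto $Z\setminus(\HH\times\{0\})$, and this set lies in $Y$. Consequently the coefficient of $\theta_t^N$ in $A_\rho^2$ is a nowhere vanishing function of $\tau$. We divide by it, and change $\theta_t$ by a polynomial in the other $\theta_i$. Writing $u=\theta_t$ and $\beta=(\tau,(\theta_i)_{i\ne t})$, we obtain for $D$ an equation
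\[
\Delta(\beta,u)=u^N+a_2(\beta)u^{N-2}+\dots+a_N(\beta).
\]
This normalization determines $u$ up to a unit of $\mathcal O(\HH)$. The lines on which $\beta$ is constant do not depend on any choice, since they are cut out by the invariants of level less than $m$.

Let $\cS=\operatorname{Sym}^N\CC$. Let $\Sigma\subset\cS$ be the set of configurations with a multiple point, and $\cS^\circ=\cS\setminus\Sigma$.

\begin{definition}
The \defn{Lyashko--Looijenga map} $\LL\colon M\to\cS$ sends $(\beta,u)$ to the multiset of roots of $y\mapsto\Delta(\beta,u+y)$. We put $M^\circ=\LL^{-1}(\cS^\circ)$.
\end{definition}

Thus $Y=\{x\mid 0\notin\LL(x)\}$, and $\LL(\zeta x)=\zeta^m\LL(x)$ for $\zeta\in\CC^*$. As $\Delta$ is reduced, $M^\circ$ is the complement of a hypersurface.

An element of $\mathrm{SL}_2(\ZZ)$ induces an automorphism of $M$ which multiplies $u$ and $\LL$ by a unit $f(\tau)$. After correction by the scalar $f(\tau)^{-1/m}$ it preserves $\LL$. We call the result a \defn{modular automorphism}. It still lifts to an automorphism of $\Omega$ normalizing $W$.

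\subsection{Labels}\label{sub:labels}
Let $\cU\subset Y$ be the set where $|u|$ exceeds the moduli of all roots of $\Delta(\beta,-)$. Scaling the $\theta_i$, $i\ne t$, to zero retracts $\cU$ onto $Z\setminus D$. By Lemma~\ref{lem:eigen}, the component $\widetilde\cU$ of $\pi^{-1}(\cU)$ containing $\Omega^c$ is the universal cover of $\cU$, with group $\langle c\rangle$. Fix a branch $\varphi$ of $\arg(u)/2\pi$ on $\widetilde\cU$. Then $\varphi\circ c=\varphi-1$.

For $x=(\beta,u)$, identify the line through $x$ with $\CC$ by $y\mapsto(\beta,u+y)$. For $\psi\in\RR$, a ray in this line with direction $e^{2\pi i\psi}$ eventually lies in $\cU$. Its end has a \defn{distinguished lift}, namely the lift to $\widetilde\cU$ on which $\varphi$ tends to $\psi$.

Using the lift for $\psi=0$ as a base point, we obtain a monodromy homomorphism
\[
\pi_1(\CC\setminus\LL(x),+\infty)\longrightarrow W,
\]
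the \defn{label} of $x$. It sends a large clockwise circle to $c$, and a small loop around a simple root to a reflection. A modular automorphism changes all labels by one automorphism of $W$.

Let $\Hur$ be the space of pairs consisting of a configuration in $\cS^\circ$ and a homomorphism with these two properties. It is a covering of $\cS^\circ$. A geometric basis of loops identifies its fibre with $\Red_T(c)$, and its monodromy with the Hurwitz action. So $\Hur$ is connected by Theorem~\ref{thm:known}. The labels define a continuous map $\lab\colon M^\circ\to\Hur$ over $\cS^\circ$.

\begin{lemma}\label{lem:finite}
\begin{itemize}
\item[(a)] For $x\in D\setminus Z$, the multiplicity of $0$ in $\LL(x)$ equals the rank $\rk(x)$ of the stabilizer of a point of $\pi^{-1}(x)$.
\item[(b)] $\LL(x)$ is a single $N$-fold point only if $x\in Z$. The map $\LL$ is proper on $C\times\CC^{n+1}$ for every compact $C\subset\HH$.
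\item[(c)] The map $\LL$ has discrete fibres on $M\setminus Z$ and is locally biholomorphic on $M^\circ$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k$ be the multiplicity in (a). A generic nearby line meets $D$ in $k$ simple points close to $x$. Loops around them can be taken as part of a geometric basis. They give $k$ reflections in one stabilizer, whose roots are independent by (H1). So $k\le\rk(x)\le n<N$. This proves the first claim of (b), and the second follows by homogeneity.

Next we use Saito's matrix \cite{Sai90}. Let $G$ be the Gram matrix of the gradients of $\tau,\theta_0,\dots,\theta_n$. Its entries are invariants. The column of $\tau$ has the entries $0$ and $-2\pi i\,m_j\theta_j$, and the entry $(i,j)$ has level $m_i+m_j$. By \eqref{eq:marks}, only the entry $(t,t)$ can involve $u^2$. We remove this term by subtracting $f(\tau)u$ times the column of $\tau$ from the column $t$, for a suitable $f$. The result has the form $uJ(\beta)+G_0(\beta)$.

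Its determinant $\det G$ is a constant times the square of the Jacobian of $\pi$. So it has the same level and divisor as $\Delta$, and equals $\Delta$ up to a unit of $\mathcal O(\HH)$. Hence $J$ is invertible. The matrix $B=-G_0J^{-1}$ has the characteristic polynomial $\Delta(\beta,-)$, and
\[
\operatorname{im}G(\beta,u)=\operatorname{im}(u-B(\beta)).
\]

Locally $\pi$ is the quotient by a finite reflection group. So $\operatorname{im}G(x)$ is the image under $d\pi$ of the fixed space of that group. It has codimension $\rk(x)$, and it is the tangent space of the submanifold of nearby points with the same rank. Thus $\rk(x)$ is the geometric multiplicity of an eigenvalue of algebraic multiplicity $k$. Together with $k\leq\rk(x)$ this proves (a). It also shows that $B(\beta)$ is diagonalizable off the axis. Therefore the subspaces $T_j=\operatorname{im}(u_j-B(\beta))$, where $u_j$ runs through the distinct eigenvalues, have intersection zero.

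Suppose that $\LL$ is constant along an analytic arc in $M\setminus Z$. Translate the arc in the $u$-direction by one of the roots. By (a) the translate has constant rank. So the tangent vectors of the arc lie in every $T_j$, and the arc is constant. Finally, on $M^\circ$ the roots are local holomorphic functions $y_j$ with $\ker dy_j=T_j$. This proves (c).
\end{proof}

\subsection{The cusp}
Put $q=\exp(2\pi i\tau/m)$. For $\eta>0$, let $M_\eta$ be the part of $M$ where $|q|<\eta$, and let $M_\infty=\{q\in\CC\mid|q|<\eta\}\times\CC^{n+1}$.

\begin{lemma}\label{lem:cusp}
For small $\eta$ there are coordinates $(\tau,\vartheta')$ on $M_\eta$ and a holomorphic map $\LL_\infty\colon M_\infty\to\cS$ such that $\LL=\LL_\infty\circ\,\kappa$. Here $\kappa=(q,\vartheta')\colon M_\eta\to M_\infty\setminus\{q=0\}$ is an infinite cyclic covering. Moreover:
\begin{itemize}
\item[(a)] $\LL_\infty$ maps $\{q=0\}$ into $\Sigma$, is proper over compact subsets of the $q$-disc, and has discrete fibres over configurations with at least two distinct points;
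\item[(b)] every fibre of $\kappa$ in $M^\circ$ carries infinitely many different labels.
\end{itemize}
\end{lemma}

\begin{proof}
For $\lambda\in\sum\ZZ_{\ge0}\Lambda_i$ put $\vartheta_\lambda=\sum_{\nu\in W_0\lambda}e^\nu$, and let $\vartheta_i=\vartheta_{\Lambda_i}$. For each $\tau$, the $\vartheta_\lambda$ with $(\lambda\mid b)=k>0$ form a basis of the invariants of level $k$ \cite{Loo76}. The coefficients of an invariant in this basis are its Fourier coefficients at the weights $\lambda$.

An element of $W_0\lambda$ has the form $\lambda-\sum n_i\alpha_i$ with $n_i\geq0$, and $n_t=0$ exactly on $W_{\rm arm}\lambda$. Since $e^{-\alpha_t}=qe^{\omega}$, we get power series in $q$ of the form
\[
\vartheta_\lambda=\sum_{\nu\in W_{\rm arm}\lambda}e^\nu+O(q),\qquad
A_\rho=\sum_{w\in W_{\rm arm}}\det(w)e^{w\rho}+O(q).
\]
So $A_\rho^2$ and the monomials in the $\vartheta_i$ are combinations of the $\vartheta_\lambda$ with coefficients holomorphic in $|q|<1$.

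At $q=0$ the $\vartheta_i$ are algebraically independent, and in each level there are as many monomials as weights $\lambda$. Hence, for small $\eta$, the transition matrices in all levels up to $Nm$ are invertible on $|q|<\eta$. It follows that $(\tau,\vartheta_0,\dots,\vartheta_n)$ are coordinates on $M_\eta$, and that $A_\rho^2=P(q,\vartheta)$ for a polynomial $P$ with coefficients holomorphic on this disc.

We compute $P(0,\vartheta)$. For an arm of weight $p$, let $\xi_1,\dots,\xi_p$ be the terms of the $W_{\rm arm}$-orbit sum of the fundamental weight at its outer end. At $q=0$, their elementary symmetric functions are the $\vartheta_i$ along that arm, followed by $\xi_1\cdots\xi_p=e^\Lambda=\vartheta_t$. Let $f_1,\dots,f_r$ be the polynomials $\prod_j(X-\xi_j)$ of the arms. As $N=2+\sum(p_i-1)$, the Vandermonde formula gives
\[
P(0,\vartheta)=\vartheta_t^{\,2}\prod_{i=1}^r\operatorname{disc}(f_i).
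\]

This polynomial has degree $N$ in $\vartheta_t$ and a constant leading coefficient. Its roots are $0$, taken twice, and up to sign the critical values of the $f_i-f_i(0)$. If all roots coincide, then $f_i-f_i(0)=X^{p_i}$ for all $i$, so $\vartheta_j=0$ for $j\ne t$.

Define $\LL_\infty$ from $P$ as $\LL$ was defined from $\Delta$. Then $\LL=f(\tau)\LL_\infty(q,\vartheta)$ for a unit $f$, and we put $\vartheta_i'=f^{m_i/m}\vartheta_i$. Properness follows by homogeneity. In particular the fibres inside $\{q=0\}$ are finite. With Lemma~\ref{lem:finite}(c) this proves (a).

The $\vartheta_i$ are invariant under the translation by $\Lambda$, which adds $m$ to $\tau$. So a generating deck transformation of $\kappa$ is induced by a map $x\mapsto x+\Lambda+h(\tau)b$. This map preserves $\Omega^c$ and $u$, so it shifts $\varphi$ by a constant integer. The translation by $h(\tau)b$ commutes with $W$. Hence the deck transformation conjugates the labels by the translation by $\Lambda$ times a fixed power of $c$. By Lemma~\ref{lem:eigen}, its $km$-th power conjugates them by the translation by $km\Lambda$. For $k\neq0$ this fixes $s_\alpha$ only if $(\alpha\mid\Lambda)=0$. Now (b) follows from (H1).
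\end{proof}

\begin{lemma}\label{lem:local}
Let $y\in\cS$ have at least two distinct points, and let $U$ be a neighbourhood of $y$. For every sufficiently small connected open neighbourhood $U'$ of $y$, each component $\cN$ of $\LL^{-1}(U')$ has, up to a modular automorphism, one of the following forms.
\begin{itemize}
\item[(i)] $\cN$ is relatively compact in a coordinate polydisc $O\subset\LL^{-1}(U)$.
\item[(ii)] $\cN=\kappa^{-1}(\cN_\infty)$, where $\cN_\infty$ is a component of $\LL_\infty^{-1}(U')$ that contains a point over $y$ with $q=0$, and is relatively compact in a polydisc $O\subset\LL_\infty^{-1}(U)$ centred at that point.
\end{itemize}
In particular, $\LL\colon M^\circ\to\cS^\circ$ is a covering.
\end{lemma}

\begin{proof}
Choose a compact $C\subset\HH$ such that every $\mathrm{SL}_2(\ZZ)$-orbit meets $C$ or $\{|q|\le\eta/2\}$. The fibre of $\LL$ over $y$ has finitely many points with $\tau\in C$, and that of $\LL_\infty$ has finitely many with $|q|\le\eta/2$. Surround each of them by a small polydisc $O$ over $U$ whose closure contains no other point of the fibre. We require that $O$ meets $\{q=0\}$ only if it is centred there.

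Let $U'$ be small. Then the preimages of $\overline{U'}$ miss the boundaries of the polydiscs. By properness, their parts over $C$ and over $\{|q|\le\eta/2\}$ lie in the polydiscs. After a modular automorphism, $\cN$ therefore meets some $O$ or $\kappa^{-1}(O)$, and so it is contained in it.

If $O\subset M_\infty$ misses $\{q=0\}$, then $\kappa^{-1}(O)$ is a disjoint union of polydiscs, and we are again in case (i). Otherwise let $\cN_\infty\subset O$ be the component containing $\kappa(\cN)$. It is finite over $U'$, so it contains the centre. Its preimage under $\kappa$ is connected, because $\cN_\infty$ contains a small loop around $\{q=0\}$. This is case (ii).

For $y\in\cS^\circ$, case (ii) is excluded by Lemma~\ref{lem:cusp}(a). If $U'$ is a ball, the proper local homeomorphism $\cN\to U'$ is bijective.
\end{proof}

\subsection{Labels determine points}

\begin{proposition}\label{prop:labels}
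The map $\lab\colon M^\circ\to\Hur$ is a homeomorphism.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:local} it is a covering of connected spaces. We extend it to a universal covering and show that this has no deck transformation other than the identity.

\smallskip\noindent\emph{Step 1: extension in codimension one.}
Let $\cS^*\subset\cS$ consist of the configurations with at least $N-1$ distinct points, and let $M^*=\LL^{-1}(\cS^*)$. By Lemma~\ref{lem:finite}, $M\setminus M^*$ has codimension at least two. So $M^*$ is simply connected.

Let $y\in\cS^*\cap\Sigma$, with colliding roots $y_1,y_2$. Let $U'$ be a small polydisc around $y$ in the coordinates $(y_1-y_2)^2,\ y_1+y_2,\ y_3,\dots,y_N$. The components of $\Hur$ over $U'\setminus\Sigma$ are cyclic coverings. Their degrees exceed $1$, because the reflections in a reduced factorization are distinct. Adding the branch divisor to every component of finite degree gives a connected manifold $\Hur^*$.

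A component $\cN$ of type (i) over $U'$ is a finite cyclic branched covering. So it has a coordinate $z$ with $z^e=(y_1-y_2)^2$. Near the double root, $D$ is then the product of the plane curve $v^2=z^e$ with a smooth factor. By Lemma~\ref{lem:finite}(a) it is also the discriminant of type $A_1\times A_1$ or $A_2$, times a smooth factor. Hence $e$ is $2$ or $3$. As $e$ is prime, $\cN\cap M^\circ$ maps bijectively onto a component of $\Hur$ over $U'\setminus\Sigma$.

In type (ii), $\cN_\infty\to U'$ is likewise a cyclic branched covering. Its divisor over $\Sigma$ is irreducible, and so equals $\{q=0\}$. Thus $\cN\subset M^\circ$, and by Lemma~\ref{lem:cusp}(b) it covers a component of infinite degree.

It follows that $\lab$ extends to a covering $M^*\to\Hur^*$, which is universal.

\smallskip\noindent\emph{Step 2: deck transformations.}
Let $g$ be a deck transformation. It preserves $\LL$ and is holomorphic. By Hartogs' theorem and the maximum principle, it extends to an automorphism of $M$. It commutes with $\CC^*$ and with the translations in $u$, because their vector fields are lifted through $\LL$.

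For $x\in M^\circ\setminus D$, a point of $\pi^{-1}(x)$ is given by an element of $W$ and a path from $+\infty$ to $0$ in $\CC\setminus\LL(x)$. The label of $x$ determines when two such pairs give the same point. So $g$ lifts to a $W$-equivariant automorphism $\tilde g$ of $\pi^{-1}(M^\circ\setminus D)$ which preserves the distinguished lifts. As $\pi$ is locally a finite quotient map, $\tilde g$ is locally bounded and extends to $\Omega$. It commutes with the translations by $\CC b$.

By Liouville's theorem, $\tau\circ g=\gamma(\tau)$ depends only on $\tau$. On $\Omega/\CC b$ the map $\tilde g$ therefore has the form $(\tau,v)\mapsto(\gamma(\tau),h_\tau(v))$, and \eqref{eq:torus} gives
\[
h_\tau(v+\nu+\tau\nu')=h_\tau(v)+\nu+\gamma(\tau)\nu'\qquad(\nu,\nu'\in Q).
\]
The derivative of $h_\tau$ is periodic for a full lattice, so $h_\tau$ is affine. Hence its linear part is the identity and $\gamma(\tau)=\tau$. Its constant term is fixed by $W_{\rm fin}$, so it vanishes.

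Thus $\tilde g(x)=x+z(x)b$ for a function $z$. Since $g$ preserves $\LL$, the function $z$ is a constant in $\frac1m\ZZ$. The translation by $zb$ changes $\varphi$ by $-mz$, while $\tilde g$ preserves the distinguished lifts. So $z=0$ and $g=\id$.
\end{proof}

\subsection{Contractible pieces}

\begin{proposition}\label{prop:pieces}
Let $C_1,\dots,C_d\subseteq\CC$ be disjoint star-shaped open sets, and let $k_1+\dots+k_d=N$. Let $U\subseteq\cS$ consist of the configurations with $k_j$ points in $C_j$ for each $j$. Then every component of $\LL^{-1}(U)$ is contractible.
\end{proposition}

\begin{proof}
We may assume that all $k_j$ are positive. Let $y_j$ be a star centre of $C_j$. If $d=1$, translate so that $y_1=0$. The action of the scalars $s\in[0,1]$ then retracts $\LL^{-1}(U)$ onto $\HH\times\{0\}$.

Let $d\ge2$. Consider the holomorphic vector field on $U$ whose flow moves a point $z\in C_j$ to $y_j+e^{-s}(z-y_j)$. It is tangent to $\Sigma$, and it contracts $U$ to the configuration $y=\sum k_j[y_j]$.

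This field lifts holomorphically to $\LL^{-1}(U)$ and to $\LL_\infty^{-1}(U)$. Off $\Sigma$ this is clear. At a general point of a divisor over $\Sigma$, either map has the form $(z_1,z_2,\dots)\mapsto(z_1^e,z_2,\dots)$, so the field lifts and is tangent to that divisor. The remaining points have codimension at least two, as the fibres are discrete. In particular, the lifted flow on $M_\infty$ preserves $\{q=0\}$.

We claim that the lifted flow on $\LL^{-1}(U)$ exists for all $s\geq0$. Consider a trajectory defined on $[0,s_0)$, and apply Lemma~\ref{lem:local} to the point of $U$ reached by its projection at time $s_0$. In case (i) the trajectory eventually stays in a compact set, so it continues. In case (ii) its image under $\kappa$ continues, and cannot reach $\{q=0\}$. So the continuation lifts. This proves the claim.

Now apply Lemma~\ref{lem:local} to $y$. The flow moves any sphere of positive dimension in $\LL^{-1}(U)$ into a component of $\LL^{-1}(U')$. Up to a modular automorphism, the sphere then lies in a polydisc $O$, or in $\kappa^{-1}(O)$, which is the product of a half-plane and a polydisc. Both are contractible subsets of $\LL^{-1}(U)$. So the components of this manifold are weakly contractible, and hence contractible.
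\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We now cover $Y$ and $K$ by open sets whose intersections have the same contractible components.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
For $\psi\in\RR$, let $Y_\psi$ be the set of $x\in M$ such that $\LL(x)$ misses the closed ray $\RR_{\ge0}e^{2\pi i\psi}$. The $Y_\psi$ with $\psi\in(0,1)$ form an open cover of $Y$. Lifting the ray from its distinguished end defines a section $\sigma_\psi\colon Y_\psi\to\Omega^{\rm reg}$, and $\sigma_\psi=c\,\sigma_{\psi+1}$.

Let $F=\{\psi_0<\dots<\psi_d\}\subset(0,1)$, and put $\psi_{d+1}=\psi_0+1$ and $Y_F=\bigcap_jY_{\psi_j}$. The equations
\[
\sigma_{\psi_{j-1}}=w_j\,\sigma_{\psi_j}\qquad(1\le j\le d+1)
\]
define locally constant functions $w_j\colon Y_F\to W$ with $w_1\cdots w_{d+1}=c$. The rays cut $\CC$ into $d+1$ open sectors, and $w_j$ is the monodromy around the $j$-th of them. Each sector is star-shaped with respect to a point on its bisector.

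The space $Y_F$ is the disjoint union of the sets $\LL^{-1}(U)$ in which the numbers $k_1,\dots,k_{d+1}$ of roots in the sectors are prescribed. By Proposition~\ref{prop:pieces} its components are contractible. Removing a hypersurface does not change the set of components. So by Proposition~\ref{prop:labels}, the components of $\LL^{-1}(U)$ correspond to the orbits on $\Red_T(c)$ of the product of the braid groups on $k_1,\dots,k_{d+1}$ strands. By (H2), these orbits correspond to the factorizations $c=w_1\cdots w_{d+1}$ with $\ell_T(w_j)=k_j$.

Hence $(w_1,\dots,w_d)$ is a homotopy equivalence from $Y_F$ to the discrete set $\cE_d$ of $d$-simplices of $K$, degenerate ones included. Omitting $\psi_j$ from $F$ corresponds to the $j$-th face map.

For $\psi\in(0,1)$, let $K_\psi\subset K$ be the set of labelled configurations with no point at $\psi$. These sets form an open cover of $K$. On $K_F=\bigcap_jK_{\psi_j}$, push the points of each interval $(\psi_{j-1},\psi_j)$, $1\le j\le d$, to its midpoint, and push the remaining points to $0$ and $1$. This retracts $K_F$ onto the same discrete set $\cE_d$, again compatibly with the face maps.

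A paracompact space with an open cover is homotopy equivalent to the homotopy colimit of the finite intersections \cite[Proposition~4.1]{Seg68}. Therefore
\[
Y\simeq\operatorname*{hocolim}_F Y_F\simeq\operatorname*{hocolim}_F\cE_{|F|-1}\simeq\operatorname*{hocolim}_F K_F\simeq K .
\]
By Proposition~\ref{prop:aspherical} these spaces are aspherical.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:lift}}]
The preceding proof identifies $\Art(W)$ with $G(\cE)$. The covering $\Omega^{\rm reg}\to Y$ has the transition functions $w_j$. So the projection $\Art(W)\to W$ restricts on $\cE$ to the isomorphism of Theorem~\ref{thm:known}. Let $g_E$ and $\delta$ be the classes of $\Thi(E)$ and $\cH$.

Every element of $\cE$ is a product of elements $\Thi(E)$, and by (H2) any two such products in the germ differ by mutations. This gives (a).

Suppose that $g_{E_1}\cdots g_{E_k}=\delta$. The same equation holds in $G(\cL)$. By Theorem~\ref{thm:germ}(a), the product is then defined in $\cL$. So $(E_1,\dots,E_k)$ is an exceptional sequence generating $\cH$. The converse is clear, and the rest of (b) follows from Theorem~\ref{thm:known}.

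By (b), the left divisors of $\delta$ are the products over the initial parts of complete exceptional sequences. One divides another if and only if both come from one such sequence, the first from a part that is no longer than the second. By \eqref{eq:ortho} this means that the corresponding subcategories are contained in one another, in the same order. This proves (c).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:garside}}]
Let $S_1,\dots,S_{p_1}$ be the simple objects of $\cT_{\infty,1}$. The categories $\lp{S_1}$ and $\lp{\{S_2,\dots,S_{p_1}\}}$ are exceptional. Their intersection is the sum of all other tubes of $\cH_\infty$. A greatest exceptional subcategory of it would contain all simple objects of $\cT_{\infty,2}$, which contradicts Lemma~\ref{lem:tube}(a). So $\cE$ is not a lattice. The other assertions follow from Propositions~\ref{prop:garside} and~\ref{prop:aspherical}, since $\Art(W)\cong G(\cE)$.
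\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:geom}}]
Part (a) holds because $K$ is aspherical and of finite dimension.

Let $Y'$ be the finite covering of $Y$ given by the kernel of $W\to W_{\rm fin}$. By \eqref{eq:torus}, it is a principal $\CC b/\ZZ b$-bundle over the family, parametrized by $\tau\in\HH$, of the complements in (b) for $C=\CC/(\ZZ+\tau\ZZ)$. Writing $v=v_1+\tau v_2$ with $v_1,v_2$ real trivializes this family topologically. A generating loop of a fibre of the bundle maps to the translation by $b$, which has infinite order in $W$. So the homotopy sequence of the bundle gives (b). It also shows that the part of $Y$ over any disc in $\HH$ is aspherical.

By Looijenga \cite{Loo78}, the base and the discriminant in (c) form a pair isomorphic to the germ of $(M,D)$ at a point of $\HH\times\{0\}$, for the corresponding type $E_n^{(1,1)}$. By the $\CC^*$-action, the local complement is homotopy equivalent to the part of $Y$ over a small disc. This proves (c).
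\end{proof}

\begin{thebibliography}{DDGKM}

\bibitem[BBNS25]{BBNS25} B.~Baumeister, I.~Burban, G.~Neaime, C.~Schwabe, \emph{Non-crossing partitions for exceptional hereditary curves}, arXiv:2512.01729.

\bibitem[BW24]{BW24} B.~Baumeister, P.~Wegener, \emph{The hyperbolic cover of an elliptic Weyl group}, arXiv:2411.06401.

\bibitem[BWY18]{BWY18} B.~Baumeister, P.~Wegener, S.~Yahiatene, \emph{Extended Weyl groups, Hurwitz transitivity and weighted projective lines I: Generalities and the tubular case}, arXiv:1808.05083.

\bibitem[BWY21]{BWY21} B.~Baumeister, P.~Wegener, S.~Yahiatene, \emph{Extended Weyl groups, Hurwitz transitivity and weighted projective lines II: a uniform approach}, arXiv:2104.07075.

\bibitem[BS78]{BS78} J.~Bernstein, O.~Schwarzman, \emph{Chevalley's theorem for complex crystallographic Coxeter groups}, Funktsional. Anal. i Prilozhen. \textbf{12} (1978), no.~4, 79--80.

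\bibitem[Bes06]{Bes06} D.~Bessis, \emph{Garside categories, periodic loops and cyclic sets}, arXiv:math/0610778.

\bibitem[Bes15]{Bes15} D.~Bessis, \emph{Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. (2) \textbf{181} (2015), 809--904.

\bibitem[Br07]{Br07} K.~Br\"uning, \emph{Thick subcategories of the derived category of a hereditary algebra}, Homology Homotopy Appl. \textbf{9} (2007), 165--176.

\bibitem[CMW04]{CMW04} R.~Charney, J.~Meier, K.~Whittlesey, \emph{Bestvina's normal form complex and the homology of Garside groups}, Geom. Dedicata \textbf{105} (2004), 171--188.

\bibitem[Che23]{Che23} Y.~Cheng, \emph{Wide subcategories of a domestic weighted projective line}, arXiv:2306.10566.

\bibitem[Che26]{Che26} Y.~Cheng, \emph{Categorifications of noncrossing partitions of type B and affine type A}, arXiv:2611.00966.

\bibitem[DDGKM]{DDGKM} P.~Dehornoy, F.~Digne, E.~Godelle, D.~Krammer, J.~Michel, \emph{Foundations of Garside theory}, EMS Tracts in Mathematics 22, 2015.

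\bibitem[Di09]{Di09} N.~Dichev, \emph{Thick subcategories for quiver representations}, Ph.D. thesis, Paderborn, 2009.

\bibitem[Ela24]{Ela24} A.~Elagin, \emph{Thick subcategories on weighted projective curves and nilpotent representations of quivers}, arXiv:2407.01207.

\bibitem[GL87]{GL87} W.~Geigle, H.~Lenzing, \emph{A class of weighted projective curves arising in representation theory of finite-dimensional algebras}, Lecture Notes in Math. 1273, Springer, 1987, 265--297.

\bibitem[HR18]{HR18} C.~Hertling, C.~Roucairol, \emph{Distinguished bases and Stokes regions for the simple and the simple elliptic singularities}, arXiv:1806.00996.

\bibitem[HK16]{HK16} A.~Hubery, H.~Krause, \emph{A categorification of non-crossing partitions}, J. Eur. Math. Soc. \textbf{18} (2016), 2273--2313.

\bibitem[IS10]{IS10} K.~Igusa, R.~Schiffler, \emph{Exceptional sequences and clusters}, J. Algebra \textbf{323} (2010), 2183--2202.

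\bibitem[IT09]{IT09} C.~Ingalls, H.~Thomas, \emph{Noncrossing partitions and representations of quivers}, Compos. Math. \textbf{145} (2009), 1533--1562.

\bibitem[Jaw86]{Jaw86} P.~Jaworski, \emph{Distribution of critical values of miniversal deformations of parabolic singularities}, Invent. Math. \textbf{86} (1986), 19--30.

\bibitem[Kac90]{Kac90} V.~Kac, \emph{Infinite-dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem[Lek83]{Lek83} H.~van der Lek, \emph{The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem[LM93]{LM93} H.~Lenzing, H.~Meltzer, \emph{Sheaves on a weighted projective line of genus one, and representations of a tubular algebra}, CMS Conf. Proc. \textbf{14} (1993), 313--337.

\bibitem[Loo76]{Loo76} E.~Looijenga, \emph{Root systems and elliptic curves}, Invent. Math. \textbf{38} (1976), 17--32.

\bibitem[Loo78]{Loo78} E.~Looijenga, \emph{On the semi-universal deformation of a simple-elliptic hypersurface singularity II: the discriminant}, Topology \textbf{17} (1978), 23--40.

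\bibitem[Loo80]{Loo80} E.~Looijenga, \emph{Invariant theory for generalized root systems}, Invent. Math. \textbf{61} (1980), 1--32.

\bibitem[MS17]{MS17} J.~McCammond, R.~Sulway, \emph{Artin groups of Euclidean type}, Invent. Math. \textbf{210} (2017), 231--282.

\bibitem[Mel04]{Mel04} H.~Meltzer, \emph{Exceptional vector bundles, tilting sheaves and tilting complexes for weighted projective lines}, Mem. Amer. Math. Soc. \textbf{171} (2004), no.~808.

\bibitem[Ope26]{Ope26} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[PS21]{PS21} G.~Paolini, M.~Salvetti, \emph{Proof of the $K(\pi,1)$ conjecture for affine Artin groups}, Invent. Math. \textbf{224} (2021), 487--572.

\bibitem[Sai85]{Sai85} K.~Saito, \emph{Extended affine root systems I: Coxeter transformations}, Publ. Res. Inst. Math. Sci. \textbf{21} (1985), 75--179.

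\bibitem[Sai90]{Sai90} K.~Saito, \emph{Extended affine root systems II: flat invariants}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 15--78.

\bibitem[Seg68]{Seg68} G.~Segal, \emph{Classifying spaces and spectral sequences}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{34} (1968), 105--112.

\end{thebibliography}

\end{document}
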